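\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assume}{Assumption}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}

\title{The zero-dispersion limit of the Korteweg--de Vries equation\\ on the half line with discontinuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}~
We determine the zero-dispersion limit of the Dirichlet problem for the Korteweg--de Vries equation on the half line, for all time and for discontinuous, incompatible data. For positive data, the condition is that the boundary value never exceeds twice an earlier value of the data. The constant two is sharp. We identify the unknown boundary values, characterize the limit by a problem of Lax--Levermore type, and show that a corner singularity produces a rarefaction wave, an undular bore, a boundary layer or a permanent stream of solitons.

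\section{Introduction}

The unified transform method (UTM) \cite{Fokas} extends inverse scattering to initial-boundary value problems (IBVPs). For linear equations it yields explicit formulae. For nonlinear integrable equations it requires boundary values that are not among the data. Unless the boundary conditions (BCs) are of the special kind called linearizable, these values must be found from a nonlinear Dirichlet-to-Neumann map \cite{Lenells}. This is the main obstacle to using the method for asymptotics.

A basic instance is the corner singularity, where the initial condition (IC) and the BC disagree at $(x,t)=(0,0)$. For linear equations, Trogdon and Biondini \cite{TB} described the solution near such a corner, and near jumps of the data, by means of special functions. It is natural to ask what a nonlinear equation makes of these singularities once nonlinearity has had time to act. We study this question for the Korteweg--de Vries (KdV) equation
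\begin{equation}\label{kdv}
q_t+6qq_x+\e^2q_{xxx}=0,\quad x>0,\ t\in(0,T],\qquad q(\cdot,0)=q_o,\quad q(0,\cdot)=g,
\end{equation}
as $\e\to0$. For constant data $q_o=c$, $g=b$, this is by scaling the long-time limit of a corner singularity.

On the whole line, the weak limit was found by Lax and Levermore \cite{LL} and by Venakides \cite{Ven} for special classes of data, and recently by Quastel and Rodriguez \cite{QR} for all $L^2$ data. A downward step produces the undular bore of Gurevich and Pitaevskii \cite{GP,EGKT}. Much less is known on the half line. Fokas and Kamvissis \cite{FK} treated linearizable BCs. For the defocusing nonlinear Schr\"odinger equation, Miller and Qin \cite{MQ} proposed a semiclassical Dirichlet-to-Neumann map and used it to build approximate solutions, and long-time asymptotics with decaying Dirichlet data are proved in \cite{ACK}. The problem \eqref{kdv} with constant data has been studied numerically and by formal asymptotics \cite{CXB,MS,Leach}, and special exact solutions with constant $g$ appear in \cite{AHS}. To our knowledge, the limit $\e\to0$ in \eqref{kdv} has not been established beyond wave breaking.

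In the present work we prove the following, for bounded measurable $q_o$ that is constant for large $x$ and for $g$ of bounded variation.
\begin{enumerate}
\item[(i)] Suppose that $q_o\ge0$ and that $g(t)$ never exceeds twice a value of $q_o$ or twice an earlier value of $\max(g,0)$. Then the unknown boundary values and the scattering phase on $x=0$ have explicit limits (Theorem~\ref{T:bdry}).
\item[(ii)] For the same data the solution has a weak limit at every time, which is characterized by a problem of Lax--Levermore type. The limit also exists if $q_o\le0$ and $g\le2\inf|q_o|$, and it is then independent of $g$ (Theorem~\ref{T:int}).
\item[(iii)] For constant data these conditions together read $b\le2|c|$, and we compute the limit (Theorem~\ref{T:corner}).
\item[(iv)] If $b>2|c|$, the boundary values never settle down, and solitons are emitted at a positive rate according to an exact sum rule (Theorem~\ref{T:sharp}). In particular, the constant $2$ cannot be increased in (i) or in the second part of (ii).
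\end{enumerate}
For a wavemaker in water of depth $H$, $q$ is proportional to $1+3\eta/(2H)$, where $\eta$ is the elevation. Thus (i) and (ii) cover all data with $|\eta|\le2H/9$. We obtain weak limits and not the phases of the oscillations, and for $b>2|c|$ we do not determine the limit completely.

We do not construct the Dirichlet-to-Neumann map. Instead we study the rate $w(\la)$ at which the Jost solution grows along the boundary. Whatever the unknown boundary values do, $w$ turns out to be the rate of a constant solution composed with a self-map of the upper half plane. One inequality, supplied by the BC, then forces this map to be the identity. The function $w$ is an analogue in time of the Floquet exponent of Johnson and Moser \cite{JM}. We borrow the subharmonicity of Lyapunov exponents from Craig and Simon \cite{CS} and the use of Jensen's inequality for Weyl functions from Kotani \cite{Kotani}. Our uniqueness proof is modeled on Kruzhkov's comparison with constants \cite{Kr}.

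The paper is organized as follows. Section~\ref{s:prelim} fixes the setting and states three technical results, which are proved in the Appendix. In Section~\ref{s:rate} we find the structure of $w$. We determine the limit on the boundary in Section~\ref{s:bdry} and in the interior in Section~\ref{s:int}. In Section~\ref{s:corner} we apply these results to the corner singularity.

\section{Preliminaries}\label{s:prelim}

\subsection{Data and solutions}

\begin{assume}\label{A}
The IC $q_o$ is real, bounded and measurable, and equals a constant $c$ for large $x$. The BC $g$ is real and has bounded variation on $[0,T]$.
\end{assume}

No compatibility condition is imposed, and $T$ is arbitrary. Let $g_\pm=\max(\pm g,0)$ and
\[
a(\tau)=\essinf q_o\quad(\tau\le0),\qquad a(\tau)=\min\Big\{\essinf q_o,\ \essinf_{(0,\tau)}g_+\Big\}\quad(\tau>0).
\]
We consider two classes of data:
\begin{itemize}
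\item[(A)] $q_o\ge0$, and $g(t)\le2a(t)$ for a.e.\ $t$;
\item[(B)] $a_*:=-\esssup q_o\ge0$, and $g(t)\le2a_*$ for a.e.\ $t$.
\end{itemize}

\begin{definition}\label{D}
A family $q^\e$, $\e\to0$, of real solutions of the KdV equation in \eqref{kdv} is \emph{admissible} for $(q_o,g)$ if
\begin{itemize}
\item $q^\e-c\in C^\infty([0,T];H^\infty(\R^+))$,
\item its data $q^\e_o$ and $g^\e$ are uniformly bounded and converge a.e.\ to $q_o$ and $g$, and
\item the $q_o^\e-c$ are supported in a fixed bounded set and the $g^\e$ have uniformly bounded variation.
\end{itemize}
\end{definition}

All results below are for an arbitrary admissible family whose limiting data satisfy Assumption~\ref{A}. So they do not depend on how, or on what scale, the jumps are smoothed.

\begin{remark}
The weak limits of $q$ and $q^2$ found below are also those of the solutions with the unsmoothed data. Indeed, Faminskii \cite{Fam} proved that for fixed $\e$ the problem \eqref{kdv} is globally well posed for $(q_o-c,g)\in L^2(\R^+)\times H^{1/3+\delta}(0,T)$ with small $\delta>0$. The function $q-c$ depends continuously on the data in $C([0,T];L^2)$, and it is smooth for smooth compatible data. Our data are limits in this norm of smooth data that equal $c$ near the corner and obey the bounds of Definition~\ref{D}. Hence the unsmoothed solution lies within $\e$ of an admissible family in $C([0,T];L^2)$. We make no other use of \cite{Fam}.
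\end{remark}

\subsection{The Lax pair and the scattering phase}

For fixed $\e$, the energy estimate with weights $e^{\beta x}/(1+\delta e^{\beta x})$, $\delta\downarrow0$, and interpolation show that $q-c$ and its derivatives decay faster than any exponential. For $\la\in\C^+$ and $b\in\R$ set
\begin{equation}\label{W}
W_b(\la)=i(4\la-2b)\sqrt{\la+b},\qquad k=\sqrt{\la+c},\qquad \theta=ikx+W_ct,
\end{equation}
with principal square roots. We note that
\[
W_b^2=-16\la^3+12b^2\la-4b^3,\qquad W_b=W_0-\tfrac32ib^2\la^{-1/2}+O(\la^{-3/2}).
\]
Let $\psi\sim e^{\theta/\e}$, $x\to\infty$, be the Jost solution of the Lax pair
\begin{equation}\label{lax}
-\e^2\psi_{xx}-q\psi=\la\psi,\qquad \psi_t=(4\la-2q)\psi_x+q_x\psi .
\end{equation}
The Weyl function $m=\e\psi_x/\psi$ is a Herglotz function, that is, it is analytic in $\C^+$ with positive imaginary part. We have
\begin{equation}\label{logpsi}
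\e\,\partial_x\log\psi=m,\qquad \e\,\partial_t\log\psi=(4\la-2q)m+\e q_x .
\end{equation}
Define
\[
\rho=\frac\e2\log\Big(\frac1\e\int_x^\infty|\psi|^2dy\Big)=\e\log|\psi|+\frac\e2\log\frac{\Im m}{\Im\la}.
\]
From \eqref{lax}, $\partial_t|\psi|^2=\partial_x\big[(8\Re\la+2q)|\psi|^2+4\e^2|\psi_x|^2\big]$. Therefore
\begin{equation}\label{rho}
\rho_x<0,\qquad \rho_t=-\frac{\Im\la}{\Im m}\big(4\Re\la+q+2|m|^2\big).
\end{equation}
The unknown boundary values $q_x$ and $q_{xx}$ do not appear in \eqref{rho}.

The function $A=e^{-\theta/\e}\psi\,(m+ik)/(2ik)$ is the reciprocal of the transmission coefficient of the operator $L^\e(x,t)=-\e^2\partial_y^2-q(y,t)$ on $\R$, where $q$ is replaced by $c$ for $y<x$. We call $\phi^\e=\theta+\e\log A$ the \emph{phase}. Let
\[
\cM^\e=\int_x^\infty(q-c)\,dy,\qquad \cE^\e=\int_x^\infty(q-c)^2dy,\qquad h^\e(t)=\e q_x(0,t),
\]
and for $s<-c$ let $N^\e(s)$ be $\e$ times the number of eigenvalues of $L^\e$ below $s$. The dispersion relation for $A$ and the first two trace formulae of Zakharov and Faddeev \cite{ZF}, which hold for rapidly decaying $L^2$ potentials, can be written as
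\begin{equation}\label{rep}
\phi^\e=\theta-\frac ik\Big(\frac{\cM^\e}2+\int_\R\frac{de^\e(s)}{s-\la}\Big),\qquad e^\e\ge0,\qquad e^\e(\R)=\frac{\cE^\e}8 .
\end{equation}
Here $e^\e$ has density $\sqrt{-s-c}\,N^\e(s)$ for $s<-c$ and $\frac\e\pi\sqrt{s+c}\,\log|A|$ for $s>-c$. In particular,
\begin{equation}\label{tail}
\Big|\phi^\e-\theta+\frac{i\cM^\e}{2k}\Big|\le\frac{\cE^\e}{8|k|\Im\la}.
\end{equation}

\begin{lemma}\label{L:bounds}
The quantities $\cE^\e(0,t)$, $\cM^\e(0,t)$ and $\|h^\e\|_{L^2(0,T)}$ are bounded uniformly in $\e$ and $t$. For bounded $\la\in\C^+$, and uniformly in $(x,t)$, the differences
\begin{equation}\label{diffs}
\phi^\e-\e\log\psi,\qquad \Re\phi^\e-\rho,\qquad \Re\phi^\e-\e\log|(\psi,\e\psi_x)|
\end{equation}
are $O(\e^{1/2}+\e|\log\Im\la|)$. For $\tau\le0$,
\begin{equation}\label{wkb0}
\phi^\e(-\tau,0,\la)\to\phi_\tau(\la):=-ik\tau-i\int_{-\tau}^\infty\big(\sqrt{\la+q_o(y)}-k\big)dy .
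\end{equation}
\end{lemma}

Thus at each point $(x,t)$ the $\phi^\e$ form a normal family. Along a convergent subsequence $\cM^\e$ converges, by \eqref{tail}. The limit $\phi$ has the form \eqref{rep} with $8e(\R)\le\liminf\cE^\e$. Its boundary values on $\R$, in the sense of distributions, satisfy
\begin{equation}\label{bv}
\Re\phi=\frac{\pi e}{\sqrt{s+c}}\ge0\quad(s>-c),\qquad \Im\phi=-\pi N(s)\quad(s<-c),
\end{equation}
where $N=\lim N^\e$ is nonnegative and nondecreasing. By \eqref{logpsi} and \eqref{rho}, limits along a common subsequence obey
\begin{equation}\label{mono}
\Re\phi(x,t)\le\Re\phi(0,t),\qquad \Im\phi(x,t)\ge\Im\phi(0,t).
\end{equation}

\subsection{Subharmonic functions}

Real parts of analytic functions in $\C^+$ are extended to $\C^-$ as even functions of $\Im\la$. ``Near'' a real set means in a complex neighborhood of it. We use three classical facts.
\begin{itemize}
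\item[(P1)] If $v$ is subharmonic and $v\le B|\Im\la|^{-2}$ in a disc of radius one, then $v\le CB$ at its center. This is a case of the Levinson--Sj\"oberg theorem \cite{Domar}.
\item[(P2)] If $v$ is subharmonic and vanishes on a connected open set, then it vanishes on the closure of that set \cite[Theorem 3.8.3]{Ransford}.
\item[(P3)] A locally bounded subharmonic function belongs to $H^1_{\rm loc}$, its Laplacian has no atoms, and every point is a Lebesgue point for it.
\end{itemize}

\begin{lemma}\label{L:two}
Let $\gamma$ be a path made of finitely many segments, on each of which either $t$ is constant or $x=0$. Suppose that $\Re\phi^\e$ converges to $X$ and $X'$ at the two endpoints, and put $X_{\min}=\liminf_\e\min_\gamma\Re\phi^\e$. Then there is a subharmonic function $\Gamma$ on $\C$ such that
\[
|X-X'|\le\Gamma\le X+X'-2X_{\min}\quad\text{a.e.}
\]
\end{lemma}

\subsection{The growth rate on the boundary}

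Fix $R>1+|c|+\sup_\e(\|q_o^\e\|_\infty+\|g^\e\|_\infty)$. Unless stated to be uniform, expansions as $\la\to\infty$ are meant in closed subsectors of $\C^+$.

\begin{proposition}\label{P}
Every sequence $\e\to0$ has a subsequence along which $h^\e\rightharpoonup h$ in $L^2(0,T)$ and
\[
\phi^\e(0,t,\la)\to\Phi(t,\la)=\phi_0(\la)+\int_0^tw(t',\la)\,dt',
\]
uniformly in $t$ and locally uniformly in $\la\in\C^+$. For a.e.\ $t$ the following hold, with $b=g(t)$.
\begin{itemize}
\item[(a)] $w=(4\la-2b)M+h$, where $M$ is a Herglotz function. The function $B(t)=|M(t,i)|+|h(t)|$ is integrable.
\item[(b)] If $\Re\la>R$, then $\Re w\le-\dfrac{\Im\la}{\Im M}\big(4\Re\la+b+2|M|^2\big)<0$.
\item[(c)] $w=W_c-\frac ik\big(\alpha+\langle\dot e,(s-\la)^{-1}\rangle\big)$. Here $\alpha\in\R$, and $\dot e$ is a real distribution that vanishes on $(R,\infty)$ and is a finite positive measure on $(-\infty,-R)$. Consequently $w^2=P+o(1)$ as $\la\to\infty$, where
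\begin{equation}\label{Pdef}
P(\la)=W_c^2(\la)+(8\la-4c)\alpha-8\langle\dot e,1\rangle .
\end{equation}
\item[(d)] $h^2\le P(b/2)$. Moreover, $\limsup\int_0^T(h^\e)^2dt\le\int_0^TP(g/2)\,dt$.
\item[(e)] $|\Re w|$ extends to a subharmonic function on $\C$, bounded by $CB(1+|\la|)^3$.
\end{itemize}
\end{proposition}

\section{Structure of the growth rate}\label{s:rate}

In this section neither (A) nor (B) is assumed. We fix a time at which Proposition~\ref{P} holds and write $w=X+iY$. We first show that a single point $\sigma$ separates the part of the spectrum that enters the domain from the part that leaves it.

\begin{lemma}\label{L:sign}
There is $\sigma\in\R$ such that, in $\C^+$, $X>0$ near $(-\infty,\sigma)$ and $X<0$ near $(\sigma,\infty)$. The function $Y$ is continuous up to $\R$. It is nonincreasing on $(-\infty,\sigma]$ and nondecreasing on $[\sigma,\infty)$, and $(s-b/2)Y(s)\ge0$. Finally, $|w|\le C_rB$ for $|\la|\le r$.
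\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $\{X\ne0\}\subset\C^+$. Let $v=|X|$ on $\Omega$ and on its mirror image, and $v=0$ elsewhere. By (e) and (P3), $v\in H^1_{\rm loc}(\C)$. Test the inequality $\Delta|X|\ge0$ against $\chi\min(v/\delta,1)$, where $0\le\chi\in C_c^\infty$. This gives $\int\min(v/\delta,1)\nabla v\cdot\nabla\chi\le0$. Letting $\delta\to0$, we see that $v$ is subharmonic.

By (c), $X=-4|\la|^{3/2}\sin(\frac32\arg\la)+o(1)$. So one component $\Omega_-$ contains the far part of every closed subsector of $0<\arg\la<2\pi/3$, and one component $\Omega_+$ does the same for $2\pi/3<\arg\la<\pi$. Any other component meets a large circle in a set of arbitrarily small angular measure. For such a component the Poisson inequality gives
\[
\max_{|\la|=r}v\le\tfrac1{16}\max_{|\la|=2r}v
\]
for all large $r$, which is incompatible with the growth bound in (e). Hence $\Omega_\pm$ are the only components, and $X_\pm=\max(\pm X,0)$ are subharmonic.

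Call $s\in\R$ positive or negative if a half disc centered at $s$ lies in $\Omega_+$ or in $\Omega_-$, respectively. Any other real point lies in the closure of both sets. By (P2) and upper semicontinuity, $X$ tends to zero there. Such points cannot fill an interval. If they did, $X$ would extend across it by odd reflection, and would have one sign in a half disc at any point where its normal derivative is nonzero.

An arc in $\Omega_-$ joining two negative points cuts off a bounded region, which the connected unbounded set $\Omega_+$ cannot enter. So every point between two negative points is negative, and likewise for positive points. By (b), all points $s>R$ are negative. Let $\sigma\ge-\infty$ be the infimum of the negative points. Then every $s>\sigma$ is negative and every $s<\sigma$ is positive.

By the Cauchy--Riemann equations, $\Delta X=-2Y'(s)\,\delta_\R$. Since $X=X_+-X_-$, (e) and (P3) show that $Y'$ is a measure without atoms, with mass at most $C_rB$ on $[-r,r]$. It is nonpositive to the left of $\sigma$, where $X=X_+$, and nonnegative to the right. By (a), $Y$ has the sign of $s-b/2$, so $Y(b/2)=0$. Thus $Y$ is continuous and $|Y|\le C_rB$ on $[-r,r]$. The same bound holds in the half disc by (a) and (P1).

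It remains to exclude $\sigma=-\infty$. In that case $Y$ would be nondecreasing, nonpositive and, by (c), integrable on $(-\infty,-R)$. So it would vanish there, and $\dot e$ would have compact support. Then $w\sim W_0$ uniformly, so $X>0$ near the far negative axis. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:sub}
Define $d\ge0$ by $Y(\sigma)=-(2d)^{3/2}$. Then
\begin{equation}\label{sub}
w=W_d\circ\zeta,\qquad \zeta(\la)=\la+\int_\R\frac{d\mu(s)}{s-\la},
\end{equation}
where $\mu$ is a finite positive measure without atoms. Furthermore:
\begin{itemize}
\item[(i)] If $d=0$ or $b\le0$, then $\sigma\le0$.
\item[(ii)] If $X=0$ on $(-a,\infty)$, then $\mu$ is carried by $(-\infty,-a)$ and
\begin{equation}\label{key}
P(b/2)=-2(b-d)^2(b+2d)+48\int\Big(s+\frac b2\Big)d\mu(s).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
As $\la$ runs through $\R$, $W_d$ goes from $+\infty$ to $0$ (at $\la=-d$). It then goes down to $-i(2d)^{3/2}$ (at $\la=-d/2$), and up through $0$ (at $\la=d/2$) to $i\infty$. It is the Schwarz--Christoffel map of $\C^+$ onto
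\[
\mathcal D=\{X<0\}\cup\{X=0,\ Y<-(2d)^{3/2}\}\cup\{X>0,\ Y<0\}.
\]
We claim that $w(\C^+)\subset\mathcal D$.

The set $\{X=0\}\subset\C^+$ contains no critical point of $X$. Otherwise a loop through that point and $\Omega_+$ would enclose points of $\Omega_-$, against the maximum principle. The set contains no closed curve either. So it consists of disjoint arcs, each of which separates $\C^+$. Since $\{X\ne0\}$ has two components, there is exactly one arc, and $Y$ is strictly monotone along it. The arc tends to infinity in the direction $2\pi/3$, where $Y\to-\infty$. It also accumulates at $\sigma$, where $Y$ is continuous. Hence $Y<Y(\sigma)$ on the arc.

It follows from this and Lemma~\ref{L:sign} that $Y\le0$ on $\partial\Omega_+$. For $s=-c-\kappa^2$,
\[
\Im\frac{i}{k(\la-s)}=\frac1{\kappa^2}\Re\Big(\frac1k-\frac k{k^2+\kappa^2}\Big)\le\frac1{\kappa^2|k|}.
\]
So (c) gives $Y\le\Im W_0+o(1)$ uniformly as $\la\to\infty$. Since $\Re\la\le R$ in $\Omega_+$, we have $\Im W_0\le0$ in the far part of $\Omega_+$. By the maximum principle $Y<0$ in $\Omega_+$, and the claim follows.

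Thus $\zeta=W_d^{-1}\circ w$ is a Herglotz function, bounded on bounded sets, with $\zeta\sim\la$. The difference $P-W_d^2$ is a real linear polynomial, which we write as $48(\mu_0\la+\mu_1)$. The relation $W_d^2(\zeta)=P(\la)+o(1)$ gives
\begin{equation}\label{zexp}
\zeta=\la-\mu_0\la^{-1}-\mu_1\la^{-2}+o(\la^{-2}).
\end{equation}
This proves \eqref{sub}, with $\mu(\R)=\mu_0$.

If $d=0$, then $w$ is real and nonnegative on $(-\infty,\sigma)$, so $\zeta$ is real and nonpositive there. Hence $\mu$ is carried by $(\sigma,\infty)$, and $s\le\zeta(s)\le0$ for all $s<\sigma$. Therefore $\sigma\le0$. If $b\le0<\sigma$, then $Y(\sigma)\ge0$, so $d=0$, which we have just excluded. This proves (i).

In case (ii), $w$ extends analytically across $(-a,\infty)$ and maps this interval into $\partial\mathcal D$. So $\zeta$ is real there. Since the support of $\mu$ is then bounded above, \eqref{zexp} and monotone convergence give $\mu_1=\int s\,d\mu$. Evaluating $P=W_d^2+48(\mu_0\la+\mu_1)$ at $b/2$ yields \eqref{key}.
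\end{proof}

\section{The limit on the boundary}\label{s:bdry}

We keep the notation $w=X+iY$. By \eqref{bv}, $X$ measures the rate at which radiation is added to the solution. The next lemma shows that the boundary adds none above the level set by the data.

\begin{lemma}\label{L:rad}
Let $a\le\essinf q_o$, and suppose that $g_+\ge|a|$ a.e.\ on $(0,t_1)$. Then $X=0$ on $(-a,\infty)$ for a.e.\ $t<t_1$.
\end{lemma}

\begin{proof}
Put $\Lambda(t)=\int(s+a)_+X(t,s)\,ds$, and recall that $X=0$ on $(R,\infty)$. On $(-a,\infty)$ we have $\Re\phi_0=0$ by \eqref{wkb0} and $\Re\Phi(t_1)\ge0$ by \eqref{bv}. Hence $\int_0^{t_1}\Lambda\,dt\ge0$. It therefore suffices to prove that $\Lambda\le0$, with equality only if $X=0$ on $(-a,\infty)$.

If $b\le0$, then $a=0$, and this follows from Lemmas~\ref{L:sign} and~\ref{L:sub}(i).

Let $b>0$, so that $b\ge a$. The function $F=i\sqrt{\la+b}\,(w-W_b)$ has boundary values
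\[
\Im F=-\sqrt{-s-b}\;Y\ge0\quad(s<-b),\qquad \Im F=\sqrt{s+b}\;X\quad(s>-b),
\]
which are integrable by (c). The difference between $F$ and the Cauchy transform of $\pi^{-1}\Im F$ extends to a real entire function. It has polynomial growth and is bounded on the imaginary axis, so it is constant. Thus \eqref{Pdef} holds with $b$ in place of $c$ and $\pi^{-1}\Im F$ in place of $\dot e$, for some real $\alpha$. This gives $P(b/2)=-\frac8\pi\int\Im F\,ds$. Since $P(b/2)\ge0$ by (d),
\[
\int_{-b}^\infty\sqrt{s+b}\;X\,ds\le0 .
\]
Let $\omega(s)=(s+a)/\sqrt{s+b}$ for $s>-a$, and $\omega(s)=0$ otherwise. This function is nondecreasing, and it is strictly increasing on $[-a,\infty)$. Now
\[
\Lambda=\int_{-b}^\infty\big(\omega(s)-\omega(\sigma)\big)\sqrt{s+b}\;X\,ds+\omega(\sigma)\int_{-b}^\infty\sqrt{s+b}\;X\,ds .
\]
The first integrand is nonpositive by Lemma~\ref{L:sign}, and the second term is nonpositive. If $\Lambda=0$, the first integrand vanishes a.e., and so $X=0$ on $(-a,\infty)$.
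\end{proof}

\begin{theorem}\label{T:bdry}
Assume (A). Then, uniformly in $t\in[0,T]$ and locally uniformly in $\la\in\C^+$,
\begin{equation}\label{wkb1}
\phi^\e(0,t,\la)\to\phi_t(\la):=\phi_0(\la)+\int_0^tW_{g_+(t')}(\la)\,dt' .
\end{equation}
The unknown boundary values satisfy
\[
\e q^\e_x(0,\cdot)\to\sqrt{2g_-^3}\ \text{ strongly in }L^2(0,T),\qquad \e^2q^\e_{xx}(0,\cdot)\to-3g_-^2\ \text{ in distributions}.
\]
\end{theorem}

\begin{proof}
It is enough to identify the limits along each subsequence given by Proposition~\ref{P}. Apply Lemma~\ref{L:rad} with $a=a(t_1)$ for all rational $t_1$. The monotone function $a(\cdot)$ is continuous a.e., so $X=0$ on $(-a(t),\infty)$ for a.e.\ $t$. By Lemma~\ref{L:sub}(ii), $\mu$ is carried by $(-\infty,-a(t))$.

Suppose that $b=g(t)>0$. Since $b\le2a(t)$, we have $s+b/2<0$ for $\mu$-a.e.\ $s$. So both terms on the right of \eqref{key} are nonpositive, while $P(b/2)\ge h^2$ by (d). Hence $d=b$, $\mu=0$ and $h=0$. That is, $w=W_b$ and $P(b/2)=0$.

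Suppose that $b\le0$. On $(0,\infty)$ the function $w$ is analytic, with values in $i[0,\infty)$ and isolated zeros. So $\zeta(s)\ge d/2$ for $s>0$. Letting $s\downarrow0$ in \eqref{sub} gives $d/2\le-\int|s|^{-1}d\mu$. Hence $d=0$, $\mu=0$ and $w=W_0$. If $b<0$, the Herglotz function $M=(W_0-h)/(4\la-2b)$ has a nonpositive residue at $b/2$. So $h\ge W_0(b/2)=\sqrt{2|b|^3}$. For every $b\le0$ we also have $h^2\le P(b/2)=2|b|^3$.

In all cases, then, $w=W_{g_+}$, $h=\sqrt{2g_-^3}$ and $P(g/2)=h^2$. This proves \eqref{wkb1}. By the second part of (d), $\limsup\|h^\e\|_{L^2}\le\|h\|_{L^2}$, so $h^\e$ converges strongly. Finally, the equation gives
\begin{equation}\label{mass}
\partial_t\cM^\e=3(q^2-c^2)+\e^2q_{xx}.
\end{equation}
By \eqref{wkb1} and \eqref{tail}, the left side at $x=0$ tends to $3(g_+^2-c^2)$ in distributions. This proves the last assertion.
\end{proof}

In case (B) the solution may oscillate at the boundary, because shocks formed in the interior leave through it. We only need to know that nothing comes back.

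\begin{lemma}\label{L:out}
Assume (B). Then $\Im\Phi(t,\cdot)=0$ on $(-\infty,a_*]$, and $\Re\Phi(t,\la)$ is nonincreasing in $t$ when $\Re\la>0$.
\end{lemma}

\begin{proof}
On $(-\infty,a_*]$ the function $\phi_0$ is real, so $\Im\Phi=\int_0^tY\,dt'$. This is continuous in $s$ by Lemma~\ref{L:sign} and dominated convergence. Since $a_*\le-c$, it is nonpositive and nonincreasing by \eqref{bv}. It is nonnegative at $s=a_*$, because $a_*\ge g/2$. Hence it vanishes.

For a.e.\ $t$ we thus have $Y=0$ on $(-\infty,a_*]$ and $Y\ge0$ on $\R$. So $d=0$ and $\sigma\le0$. The function $X-\Re W_0$ is then harmonic and bounded in $\C\setminus[0,\infty)$, with nonpositive boundary values. Therefore $X\le\Re W_0$, and $\Re W_0\le0$ when $\Re\la>0$.
\end{proof}

\section{The limit in the interior}\label{s:int}

Let $X_\tau=\Re\phi_\tau$, where $\phi_\tau$ is given by \eqref{wkb0} for $\tau\le0$ and by \eqref{wkb1} for $\tau>0$. These functions are explicit in terms of the data, and they are continuous in $\tau$ and $\la\in\C$. Fix $x\ge0$ and $t\in[0,T]$, and set
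\[
\text{(A):}\quad \bar\tau=t,\quad J_\tau=(-\infty,-a(\tau));\qquad\qquad
\text{(B):}\quad \bar\tau=0,\quad J_\tau=(a_*,\infty).
\]
We write $J=J_{\bar\tau}$. In both cases $J_\tau\subset J$ for $\tau\le\bar\tau$. From here to the end of Section~\ref{s:below}, $X$ denotes the real part of the phase at $(x,t)$.

\begin{definition}\label{D:LL}
A solution of the \emph{Lax--Levermore problem} at $(x,t)$ is a locally bounded function $X$ on $\C$, even in $\Im\la$, harmonic off $\R$, and continuous except possibly at $-c$ and at the endpoint of $J$, such that:
\begin{itemize}
\item[(1)] $X-\Re\theta\to0$ uniformly as $\la\to\infty$;
\item[(2)] $X\ge0$ on $(-c,\infty)$, and $X\le X_{\bar\tau}$ on $J$;
\item[(3)] on $\R\setminus\bar J$, $X$ vanishes in case (A) and is harmonic in case (B);
\item[(4)] $|X-X_\tau|$ is subharmonic near $J_\tau$ for every $\tau\le\bar\tau$.
\end{itemize}
\end{definition}

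\begin{theorem}\label{T:int}
Assume (A) or (B). At every $(x,t)$ the Lax--Levermore problem has a solution $X$, which is unique apart from its values at the two exceptional points, and $\Re\phi^\e(x,t,\cdot)\to X$ in $\C^+$. Define
\[
\cM(x,t)=\lim_{\la\to-\infty}2|\la|^{1/2}(\Re\theta-X).
\]
Then, as $\e\to0$,
\[
q^\e(\cdot,t)-c\rightharpoonup-\partial_x\cM\ \text{ in }L^2(\R^+)\text{ for every }t,\qquad (q^\e)^2\to c^2+\tfrac13\partial_t\cM\ \text{ in distributions}.
\]
In case (B) these limits do not depend on $g$.
\end{theorem}

\begin{proof}
We begin with an observation about the values of the $X_\tau$.
\begin{itemize}
\item[($*$)] Let $s\in J\setminus\{-c\}$ and $y<X_{\bar\tau}(s)$, with $y>0$ if $s>-c$. Then $y=X_\tau(s)$ for some $\tau\le\bar\tau$ with $s\in J_\tau$.
\end{itemize}
Indeed, as $\tau\to-\infty$, $X_\tau(s)$ tends to $-\infty$ if $s<-c$ and to $0$ if $s>-c$. So the value $y$ is attained at some $\tau$. If $s\notin J_\tau$, we would be in case (A) with $s\ge-a(\tau)\ge-c$. Then $X_\tau(s)=0$, whereas $y>0$.

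\emph{Uniqueness.} Let $X^1$ and $X^2$ be solutions, and suppose that $X^1(s)>X^2(s)$ at some $s\in J\setminus\{-c\}$. By (2) and ($*$), there is $\tau$ with $s\in J_\tau$ and $X^1(s)>X_\tau(s)>X^2(s)$. Near $s$,
\[
X^1-X^2=|X^1-X_\tau|+|X^2-X_\tau|,
\]
which is subharmonic by (4). Together with (3), this shows that $(X^1-X^2)_+$ is subharmonic off two points. It is bounded and tends to zero at infinity, so it vanishes. By symmetry $X^1=X^2$.

\emph{Existence and convergence.} Take a subsequence as in Proposition~\ref{P} along which $\phi^\e(x,t,\cdot)$ also converges, to $\phi$ say. We show that $X=\Re\phi$ solves the problem. Convergence of the whole family then follows from uniqueness.

By \eqref{bv} and \eqref{mono}, the measure $e$ of $\phi$ is bounded by that of $\Phi(t)$ away from $-c$. The latter vanishes on $(R,\infty)$ by (c). By Theorem~\ref{T:bdry} or Lemma~\ref{L:out}, it also vanishes on $(-\infty,-R)$ and on $\R\setminus\bar J$. This gives (1) and (3).

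Let $\tau\le\bar\tau$. Join $(x,t)$ to $(0,t)$ by a segment. Continue along the boundary of the quarter plane to $(0,\tau)$ if $\tau\ge0$, or to $(-\tau,0)$ if $\tau<0$. We claim that for this path
\begin{equation}\label{min}
X_{\min}=\min(X,X_\tau)\quad\text{near }J_\tau .
\end{equation}
On a segment with $t$ constant, the minimum is attained in the limit at the right end, since $\rho_x<0$. It remains to examine the segment on $x=0$. In case (B), Lemma~\ref{L:out} and \eqref{mono} give $\Re\Phi(t')\ge\Re\Phi(t)\ge X$ for $t'\le t$. In case (A), we have $0\le g_+(t')\le2a(\tau)$ for a.e.\ $t'>\tau$. Writing $\sqrt{\la+b}=k_1+ik_2$, we find
\[
\Re W_b=k_2\,(6b+4k_2^2-12k_1^2).
\]
The last factor is positive for real $\la<-a(\tau)$ and $b\in[0,2a(\tau)]$. By compactness, it is positive for all these $b$ in one neighborhood of $J_\tau$. So $X_{t'}\ge X_\tau$ there. This proves \eqref{min}.

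By Lemma~\ref{L:two}, there is a subharmonic function $\Gamma_\tau\ge|X-X_\tau|$, with equality off $\R$ near $J_\tau$. In particular $X$ is locally bounded. We have also seen that $X\le X_{\bar\tau}$ near $J$, so we may define $X=X_{\bar\tau}-\Gamma_{\bar\tau}$ on $J$. By (P3), $|X-X_\tau|=\Gamma_\tau$ at every point of $J_\tau$, and the first inequality in \eqref{bv} holds at every point of $J\cap(-c,\infty)$. This gives (2) and (4).

To prove continuity at $s\in J\setminus\{-c\}$, let $\delta>0$. Using ($*$), or taking $\tau=\bar\tau$, choose $\tau$ with $s\in J_\tau$ and $\Gamma_\tau(s)<\delta$. By upper semicontinuity, $|X-X_\tau|<\delta$ near $s$. Since $X_\tau$ is continuous and $\delta$ is arbitrary, $X$ is continuous at $s$.

\emph{Weak limits.} By \eqref{tail}, $\cM^\e\to\cM$ at every point, and the convergence is locally bounded. Since $q^\e-c=-\partial_x\cM^\e$ is bounded in $L^2(\R^+)$, the first limit follows. The second follows from \eqref{mass}. In case (B), $g$ does not occur in Definition~\ref{D:LL}.
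\end{proof}

\section{The IBVP with a corner singularity}\label{s:corner}

We now take $q_o=c$ and $g=b$ constant. Then (A) or (B) holds exactly when $b\le2|c|$. The two critical lines can be recognized in the formal solutions of \cite{MS,Leach}. At $b=2c>0$ the trailing edge of the bore is at rest, and $b=-2c>0$ is the crest value of a stationary soliton.

\subsection{The case $b\le2|c|$}\label{s:below}

\begin{theorem}\label{T:corner}
Let $b\le2|c|$. The weak limit $\bar q$ of $q^\e$ is the following function of $\xi=x/t$.
\begin{itemize}
\item[(i)] (Boundary layer.) If $c\le0$, then $\bar q=c$.
\item[(ii)] (Rarefaction wave.) If $c>0$ and $b\le c$, then $\bar q=\max\{b_+,\min(\xi/6,c)\}$.
\item[(iii)] (Undular bore.) If $0<c<b\le2c$, then $\bar q=b$ for $\xi<12c-6b$ and $\bar q=c$ for $\xi>4b+2c$. In between,
\[
\bar q=r+c-b+2(b-c)\frac EK,\qquad \xi=V(r):=2(b+c+r)-\frac{4(r-c)(1-\beta)K}{E-(1-\beta)K},
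\]
where $c<r<b$, and $K$ and $E$ are the complete elliptic integrals with parameter $\beta=(r-c)/(b-c)$.
\end{itemize}
Outside the wedge $12c-6b\le\xi\le4b+2c$ of case (iii), the convergence is strong in $L^2_{\rm loc}$ of the open quarter plane.
\end{theorem}

\begin{proof}
In each case we exhibit $\phi$ such that $X=\Re\phi$ satisfies Definition~\ref{D:LL}. Our candidates are continuous on $\C$. On $\R$ write $n=-\Im\partial_\la\phi$ and $n_\tau=-\Im\partial_\la\phi_\tau$, so that $\Delta X=2n\,\delta_\R$. Then (4) holds provided that
\begin{equation}\label{test}
(X-X_\tau)(n-n_\tau)\ge0\quad\text{a.e.\ on }J_\tau .
\end{equation}
Here $\phi_\tau=-ik\tau$ for $\tau\le0$ and $\phi_\tau=\tau W_{b_+}$ for $\tau>0$. Put
\[
\phi^{[v]}=ix\sqrt{\la+v}+tW_v=i\sqrt{\la+v}\,\big(4t(\la+v)+x-6vt\big).
\]

(i) Take $\phi=\phi^{[c]}=\theta$. Then $X=X_\tau=0$ on $J$, and all the conditions hold.

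(ii) Take $\phi=\phi^{[v]}$ with $v=\bar q$. Conditions (1) and (3) are clear. Since $\partial_v\phi^{[v]}$ is a multiple of $x-6vt$, we have $\phi_x=i\sqrt{\la+v}$ and $\partial_t\phi=W_v$. So $X$ decreases in $x$ from the value $X_t$ at $x=0$. If $v<c$ then $x\le6vt$, so $X\ge0$ on $(-c,-v)$. This gives (2). On $J_\tau$ we have $n_\tau=0$, and $n=0$ except on $(-v,-b_+)$. If this interval is nonempty, then $x\ge6vt$, and on it $n\le0$ and $X=0\le X_\tau$. So \eqref{test} holds.

(iii) Take $\phi=\phi^{[b]}$ for $\xi\le12c-6b$ and $\phi=\phi^{[c]}$ for $\xi\ge4b+2c$. In between, let
\begin{equation}\label{gp}
\partial_\la\phi=6it\,\frac{(\la-\gamma)\sqrt{\la+r}}{\sqrt{\la+b}\,\sqrt{\la+c}},\qquad \phi(-b)=0,
\end{equation}
where $\gamma(r)\in(-r,-c)$ is chosen so that the integral of \eqref{gp} over $(-r,-c)$ vanishes. Then $\phi$ is real on $(-\infty,-b)$ and imaginary on $(-c,\infty)$, so its expansion at infinity has no constant term. Thus (3) holds, and (1) reduces to $\xi=6(r-b-c)-12\gamma$. The substitution $\la=-c-(r-c)\sin^2u$ in the definition of $\gamma$ turns this into $\xi=V(r)$.

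Differentiating the condition on $\gamma$ shows that $\gamma'<0$. Hence $V$ increases from $12c-6b$ to $4b+2c$, and at these values \eqref{gp} reduces to $\phi^{[b]}$ and $\phi^{[c]}$. Differentiating \eqref{gp} in $x$ gives
\[
\partial_\la\phi_x=\frac i2\,\frac{\la-\gamma_1}{\sqrt{\la+b}\,\sqrt{\la+r}\,\sqrt{\la+c}},\qquad \gamma_1=-b+(b-c)\frac EK,
\]
where $\gamma_1$ is again fixed by the vanishing of the integral over $(-r,-c)$. It follows that $\Re\phi_x\le0$ on $\R$, which gives (2). The expansion of $\phi_x$ at infinity gives $\bar q=2\gamma_1+b+c+r$, as stated.

In all three regions $n=n_\tau=0$ on $(-\infty,-b)$. On $(-b,-c)$, the formulae for $\phi$ give
\[
X\le0,\qquad n\ge0,\qquad Xn=0,
\]
which are the variational conditions of \cite{LL}. On the same interval $X_\tau\le0=n_\tau$ for $\tau\le0$. For $\tau>0$ we have $X_\tau=0\le n_\tau$, because $-c\le-b/2$. So \eqref{test} holds.

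Finally, wherever $\phi=\phi^{[v]}$ we have $\partial_t\phi=W_v$, and hence $\partial_t\cM=3(v^2-c^2)$. So $q^\e\to v$ and $(q^\e)^2\to v^2$ weakly there, which implies strong convergence.
\end{proof}

\subsection{The case $b>2|c|$}

\begin{theorem}\label{T:sharp}
Let $b>2|c|$, $k_*=\sqrt{c+b/2}$ and $t>0$.
\begin{itemize}
\item[(i)] Every limit $N(t,\cdot)$ of the counting functions $N^\e$ at $x=0$ satisfies
\begin{equation}\label{law}
\int_0^\infty\frac{N(t,-c-\kappa^2)}{k_*^2+\kappa^2}\,d\kappa=(b-c)\,t .
\end{equation}
In particular, $L^\e(0,t)$ has at least $\e^{-1}\big(\frac2\pi(b-c)k_*t-o(1)\big)$ eigenvalues.
\item[(ii)] No subsequence of $\phi^\e(0,t,\cdot)$ converges to $tW_b$, and no subsequence of $q^\e$ converges weakly to $c$ in the quarter plane.
\item[(iii)] No subsequence of $(\e q^\e_x,\e^2q^\e_{xx})(0,\cdot)$ converges in $L^1(0,T)$.
\end{itemize}
\end{theorem}

\begin{proof}
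We work along a subsequence as in Proposition~\ref{P}. Here $\phi_0=0$. By Lemma~\ref{L:rad} with $a=c$, $\Re w$ and $\Re\Phi$ vanish on $(-c,\infty)$. This interval contains $b/2$, where $\Im w$ vanishes too. So $w$ and $\Phi$ are analytic near $b/2$ and vanish there.

(i) By Lemma~\ref{L:sign}, $\Phi$ is bounded on bounded sets, so $N$ is bounded. Formula \eqref{rep} therefore becomes
\begin{equation}\label{pure}
\Phi=tW_c-2ik\int_0^\infty\frac{N(t,-c-\kappa^2)}{k^2+\kappa^2}\,d\kappa ,
\end{equation}
up to multiples of $k^{-1}$ and $k^{-3}$. These are excluded by boundedness at $k=0$. Setting $\la=b/2$, where $W_c=2i(b-c)k_*$, gives \eqref{law}. The left side of \eqref{law} is at most $\pi\sup N/(2k_*)$, which gives the count.

(ii) If $\Phi(t)=tW_b$, then $\pi N=t(2b-4s)\sqrt{s+b}$ on $(-b,-c)$. This is decreasing on the nonempty interval $(-b/2,-c)$, which is impossible.

Suppose that $q^\e\rightharpoonup c$. Then $\cM^\e(x,t)\to\cM(0,t)$ in distributions. By \eqref{mass}, $3(q^\e-c)^2$ tends to $\partial_t\cM(0,t)$, which is independent of $x$. It must vanish, because $\cE^\e$ is bounded. But \eqref{pure} and \eqref{law} give $\cM(0,t)=4\int_0^\infty N\,d\kappa>0$, whereas $\cM(0,0)=0$.

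(iii) Suppose that the pair converges to $(h,h_2)$. On $x=0$ the vector $(\psi,\e\psi_x)$ solves a system $\e\partial_t\Psi=G^\e\Psi$, where
\[
G^\e\to G=\begin{pmatrix}h&4\la-2b\\ h_2-(4\la-2b)(\la+b)&-h\end{pmatrix}\quad\text{in }L^1(0,T).
\]
Let $t_0$ be a Lebesgue point of $G$ and $w$, and let $\la$ be large and imaginary. The eigenvalues of $G(t_0)$ are $\pm p$, where $p^2=W_b^2+(4\la-2b)h_2+h^2$ and $p\sim W_b$. The left eigenvector for $p$ is $(-m_-,1)$, where $m_-=-(p+h)/(4\la-2b)\in\C^-$. Since $m\in\C^+$, the ratio $(1+|m|)/|m-m_-|$ is bounded. Hence
\[
\e\,\partial_t\log\big(\psi\,(m-m_-)\big)=p+O\big(|G^\e(t)-G(t_0)|\big).
\]
Integrating and letting $\e\to0$, we get $w(t_0)=p$. So $w^2=W_b^2+(4\la-2b)h_2+h^2$ identically in $\la$. Since $w^2$ has a double zero at $b/2$, we have $h=h_2=0$. Thus $w=W_b$ for a.e.\ $t$, contradicting (ii).
\end{proof}

\begin{remark}
Let $q$ be a global smooth solution with $\e=1$, such that $q(x,0)=c$ for large $x$ and $q(0,t)=b$ for large $t$. Then $q(x/\e,t/\e)$ is an admissible family. Hence, if $b\le2|c|$, then $q(\xi t,t)\rightharpoonup\bar q(\xi)$ as $t\to\infty$, however large the initial transient is. If $b>2|c|$, the pair $(q_x,q_{xx})(0,t)$ has no limit. In the case $c=0<b$ computed in \cite{CXB}, at least $(\sqrt2/\pi-o(1))\,b^{3/2}t$ solitons have been created by time $t$.
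\end{remark}

\appendix
\section*{Appendix}
\renewcommand\thesubsection{A.\Roman{subsection}}
\renewcommand\theequation{A.\arabic{equation}}
\setcounter{subsection}{0}
\setcounter{equation}{0}

\subsection{Uniform estimates}

\begin{proof}[Proof of Lemma~\ref{L:bounds}]
Let $|\la|\le r$ and $f(y)=\psi(x+\e y,t)$. Then $f''=-(q+\la)f$, and the coefficient has $L^1(0,1)$ norm at most $S=C_r+(\cE^\e/\e)^{1/2}$. On an interval whose length is a small multiple of $1/S$, $f$ is close to its tangent line at $0$. Hence
\[
\frac{\Im m}{\Im\la}\,|f(0)|^2=\int_0^\infty|f|^2dy\ge\frac{(1+|m|^2)\,|f(0)|^2}{CS^3}.
\]
So $|m|$ and $1/\Im m$ are at most $CS^3/\Im\la$. Also $m$ and $ik$ lie in $\C^+$, and $|k|^2\ge\Im\la$. It follows that the differences \eqref{diffs} are at most
\begin{equation}\label{err}
C_r\big(\e^{1/2}(1+\cE^\e)^{1/2}+\e|\log\Im\la|\big).
\end{equation}

Now let $x=0$. The conservation law for $q^2$ and \eqref{mass} give
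\begin{equation}\label{energy}
\partial_t\cE^\e+(h^\e)^2=2(g^\e-c)\,\partial_t\cM^\e+W_c^2(g^\e/2).
\end{equation}
We integrate by parts and use the bound on the variation of $g^\e$ to obtain
\begin{equation}\label{EM}
\sup_t\cE^\e+\|h^\e\|_{L^2}^2\le C\big(1+\sup_t|\cM^\e|\big).
\end{equation}
To bound $\cM^\e$, take $k=(3+i)K$ with $K$ so large that $\Re\la>R$. By \eqref{logpsi} and \eqref{rho},
\[
\rho_t\le-2\Im\la\,|m|,\qquad \e\,\partial_t\arg\psi\ge-4\Im\la\,|m| .
\]
So $\rho$ decreases and $\e\arg\psi-2\rho$ increases. By \eqref{err}, these functions are close to $\Re\phi^\e$ and $\Im\phi^\e-2\Re\phi^\e$. Since $-i/(2k)=-(1+3i)/(20K)$, the term $-i\cM^\e/(2k)$ in $\phi^\e$ contributes $-\cM^\e/(20K)$ to each of them. By \eqref{tail}, the two monotonicity properties therefore bound $\cM^\e$ from both sides:
\[
|\cM^\e|\le CK^{-2}\cE^\e+C_K(1+\cE^\e)^{1/2}.
\]
Here $C$ is independent of $K$. For large $K$, this and \eqref{EM} give the uniform bounds. Then \eqref{err} gives the estimate of \eqref{diffs}.

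Finally, $m(x,0,\la)$ is the Weyl function of $-\partial_y^2-q_o^\e(x+\e y)$ on $y>0$. These potentials are uniformly bounded and converge to the constant $q_o(x)$ in $L^1_{\rm loc}(dx\,dy)$. On a bounded set of potentials, the Weyl function at a fixed $\la\in\C^+$ is bounded and is continuous for local $L^1$ convergence. So $m\to i\sqrt{\la+q_o}$ in $L^1_{\rm loc}(dx)$. Integrating \eqref{logpsi} gives \eqref{wkb0}.
\end{proof}

\subsection{Transfer matrices}

\begin{proof}[Proof of Lemma~\ref{L:two}]
Let $\mathcal T(\la)$ be the transfer matrix of \eqref{lax} along $\gamma$, acting on $(\psi,\e\psi_x)$. It is entire, real on $\R$, and has determinant one. So $\Gamma^\e=\e\log\|\mathcal T\|$ is nonnegative, even and subharmonic. Since $\|\mathcal T\|=\|\mathcal T^{-1}\|$, Lemma~\ref{L:bounds} gives $\liminf\Gamma^\e\ge|X-X'|$ in $\C^+$.

A second solution along $\gamma$ is $(\psi f,\ m\psi f+1/\psi)$, where
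\[
f=\e^{-1}\int\psi^{-2}\big(dx+(4\la-2q)\,dt\big)
\]
and the integral starts at the first endpoint. Wherever $dt\ne0$ we have $q=g^\e$, which is bounded. Let unprimed and primed quantities refer to the two endpoints. Then
\[
\|\mathcal T\|\le C(1+|m|)(1+|m'|)\big(|\psi/\psi'|+|\psi'/\psi|+|\psi\psi'f'|\big).
\]
Hence $\limsup\Gamma^\e\le X+X'-2X_{\min}$. The same inequality, with \eqref{tail} and Lemma~\ref{L:bounds}, gives $\Gamma^\e\le C_r|\Im\la|^{-2}$ for $|\la|\le r$. By (P1) the $\Gamma^\e$ are locally uniformly bounded. A subsequence therefore converges in $L^1_{\rm loc}$ and a.e.\ to a subharmonic function $\Gamma$.
\end{proof}

\subsection{Passage to the limit on the boundary}

\begin{proof}[Proof of Proposition~\ref{P}]
Throughout, $x=0$.

\emph{Compactness.} The Herglotz representations of $m$ and $-1/m$ show that the ratio $|m(\la)/m(i)|$ and its reciprocal are at most $C(1+|\la|^2)/\Im\la$. For large $\la$ with $\arg\la=\pi/4$, \eqref{rho} then gives $|m(i)|\le-C\rho_t$. By \eqref{tail}, for every time interval $I$,
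\[
\limsup_{\e\to0}\int_I|m(i)|\,dt\le C\big(|I|\,|\la|^{3/2}+|\la|^{-1/2}\big).
\]
So, along a subsequence, the measures $(1+|m(i)|)\,dt$ converge to a finite measure $\nu$ without atoms. Write $dt=\vartheta\,d\nu$.

Passing to a further subsequence, we may assume that $h^\e\rightharpoonup h$ and, by Helly's theorem, that $g^\e$ converges everywhere to a representative of $g$. We may also assume that $\int_0^tm\,dt'\to\int_0^tM\,d\nu$, uniformly in $t$ and locally uniformly in $\la$. Here $M(t,\cdot)$ is analytic and $\Im M\ge0$. Integration by parts gives $\int_0^tg^\e m\,dt'\to\int_0^tgM\,d\nu$. By \eqref{logpsi}, $\phi^\e$ converges uniformly to
\[
\Phi=\phi_0+\int_0^tw\,d\nu,\qquad w=(4\la-2g)M+\vartheta h .
\]
By \eqref{tail}, $\cM^\e$ converges uniformly to a function $\cM(t)$. Let $e_t$ be the measure of $\Phi(t)$ in \eqref{rep}.

\emph{Proof of (a) and (c).} The function $F=ik(w-\vartheta W_c)$ is bounded by a $\nu$-integrable multiple of $(1+|\la|)^4/\Im\la$. So $\pi^{-1}\Im F$ has a distributional boundary value $\dot e$, and $e_t-e_0=\int_0^t\dot e\,d\nu$. The measure $e_0$ is supported in $[-R,R]$.

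For $\Re\la>R$, $\Re\Phi$ is nonincreasing in $t$ by \eqref{rho}. By \eqref{bv}, $e_t=0$ on $(R,\infty)$, and hence $\dot e=0$ there. On $(-\infty,-R)$,
\[
\pi\dot e=\sqrt{-s-c}\;(2g-4s)\Im M\ge0 .
\]
The mass of this measure is $\nu$-integrable, because $e_T$ is finite. Thus the Cauchy transform of $\dot e$ is defined and $\nu$-integrable. The difference $\alpha$ between $F$ and this transform satisfies $2\int_0^t\alpha\,d\nu=\cM(t)-\cM(0)$ for all $t$ and $\la$. So $\alpha$ is a real constant for $\nu$-a.e.\ $t$.

Where $\vartheta=0$, this gives $M=O(\la^{-3/2})$. That forces $M=0$, since a nonzero function with $\Im M\ge0$ cannot decay faster than $1/\la$. So the singular part of $\nu$ contributes nothing. Dividing by $\vartheta$, we may replace $\nu$ by $dt$. This proves (a) and (c).

\emph{Proof of (b).} For $\gamma=4\Re\la+g^\e>0$,
\[
\frac{\gamma+2|m|^2}{\Im m}=\sup_{u,v\in\mathbb Q}\big[2\Im m+4u\Re m-2u^2\Im m+\gamma(2v-v^2\Im m)\big].
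\]
Each expression in brackets is affine in $m$, $g^\e$ and $g^\e m$, all of which converge weakly. So (b) follows from \eqref{rho}.

\emph{Proof of (d).} Put
\[
Q=\frac{h^2+W_b^2-w^2}{4\la-2b}=-(4\la-2b)(M^2+\la+b)-2hM .
\]
A direct computation gives
\[
\Im Q=-2\Im M\,\Re w-2\Im\la\,\big(4\Re\la+b+2|M|^2\big).
\]
By (b), this is nonnegative for $\Re\la>R$. On the other hand, $h^2+W_b^2-P$ is a real linear polynomial. So by (c), $Q$ is a real constant plus
\[
\frac{h^2-P(b/2)+o(1)}{4\la-2b}.
\]
Letting $\la\to\infty$ with $\arg\la=\pi/4$ gives $h^2\le P(b/2)$.

Next, integrate \eqref{energy} over $[0,T]$. Expanding \eqref{wkb0} shows that $\cE^\e|_{t=0}\to8e_0(\R)$, and we know that $\liminf\cE^\e|_{t=T}\ge8e_T(\R)$. The uniform convergence of $\cM^\e$ and the bound on the variation of $g^\e$ give $\int(g^\e-c)\,d\cM^\e\to2\int(g-c)\alpha\,dt$. Hence
\[
\limsup\int_0^T(h^\e)^2dt\le\int_0^T\big[W_c^2(g/2)+4(g-c)\alpha-8\langle\dot e,1\rangle\big]dt=\int_0^TP(g/2)\,dt .
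\]

\emph{Proof of (e).} Let $t$ be a Lebesgue point of $B$ and $w$. Apply Lemma~\ref{L:two} to the segment from $(0,t)$ to $(0,t+\delta)$, and call the resulting function $\Gamma^{(\delta)}$. Since $\Phi$ is differentiable at $t$, both bounds in that lemma equal $\delta|\Re w|+o(\delta)$. So $\Gamma^{(\delta)}/\delta\to|\Re w|$ off $\R$. By (a) and (P1), $\Gamma^{(\delta)}/\delta\le CB(t)(1+|\la|)^3$ for small $\delta$. The convergence therefore holds in $L^1_{\rm loc}(\C)$, and the limit is subharmonic.
\end{proof}

\end{document}
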